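# The Grothendieck–Katz conjecture for Calabi–Yau categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** The periodic cyclic homology of a family of smooth proper differential $\mathbb Z/2$-graded categories carries the Getzler–Gauss–Manin connection. We prove the Grothendieck–Katz $p$-curvature conjecture for this connection when the family is Calabi–Yau. More precisely, vanishing of the $p$-curvature forces the family itself to be isotrivial. Unlike Katz's proof for varieties, the argument needs neither a lattice nor a polarization. Its main input, valid for every smooth proper family, identifies the $p$-curvature with the Frobenius twist of the Kodaira–Spencer action. This is obtained from Chen's operadic formula and a lift of the family to periodic complex cobordism. As applications, we prove a local monodromy theorem for all smooth proper $\mathbb Z/2$-graded families, and a rigidity theorem for $\mathbb Z$-graded Calabi–Yau families.

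## 1. Introduction

### 1.1. Main result and motivation

Katz proved two theorems about Gauss–Manin connections by reduction modulo primes. The first says that they are regular, with quasi-unipotent local monodromy [Ka1]. It was extended to $\mathbb Z$-graded categories by Petrov–Vaintrob–Vologodsky [PVV], and to the $t$-connection of a differential $\mathbb Z/2$-graded (d($\mathbb Z/2$)g) category by Chen [Ch]. The second theorem [Ka2] says that Gauss–Manin connections satisfy the following conjecture. For other recent cases, see [EG], [LL].

**Conjecture 1.1** (Grothendieck–Katz). *A connection whose $p$-curvature vanishes for almost all $p$ has a full set of algebraic solutions.*

This paper concerns the categorical version of the second theorem. Let $K$ be the function field of a complex variety, with transcendence basis $s_1,\dots,s_n$ and coordinate vector fields $\partial_1,\dots,\partial_n$. By a *family* we mean a smooth proper d($\mathbb Z/2$)g category over $K$. After choosing a generator, we regard it as an algebra $\mathcal A$.

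The $K((t))$-vector space $HH^{per}_*(\mathcal A)$ carries the Getzler–Gauss–Manin connection $\nabla$. All these data descend to a finitely generated ring of constants $R\subset\mathbb C$ and can be reduced modulo maximal ideals $\mathfrak m\subset R$ (Section 2.2). *Almost all* $\mathfrak m$ means all outside a proper closed subset, and $p$ always denotes the characteristic of $R/\mathfrak m$.

We use two definitions.

- $\mathcal A$ is *Calabi–Yau* if some class $\Omega\in HH_*(\mathcal A)$ identifies the bimodule dual $\mathcal A^!$ with a shift of $\mathcal A$. No lift of $\Omega$ to cyclic homology is required.
- $\mathcal A$ is *isotrivial* if, for some finite extension $L/K$, the algebra $\mathcal A\otimes_KL$ is Morita equivalent to $\mathcal A_0\otimes_{\mathbb C}L$ with $\mathcal A_0$ smooth and proper over $\mathbb C$.

**Theorem 1.2.** *For a Calabi–Yau family $\mathcal A$, the following are equivalent.*

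*(a) The $p$-curvature of $\nabla$ vanishes for a Zariski dense set of $\mathfrak m$.*

*(b) The $p$-curvature of $\nabla$ vanishes for almost all $\mathfrak m$.*

*(c) The Kodaira–Spencer classes $\kappa(\partial_i)\in HH^{even}(\mathcal A)$ vanish.*

*(d) $\mathcal A$ is isotrivial.*

*When they hold, $\nabla$ has a basis of horizontal sections over $L((t))$ for a finite extension $L/K$. In particular, Conjecture 1.1 holds for $\nabla$.*

For a $\mathbb Z$-graded family, the last assertion says that the finite-dimensional connections $HH^{per}_0$ and $HH^{per}_1$ have full sets of algebraic solutions. The theorem applies, for example, to Calabi–Yau quotients of derived categories by finite groups of Fourier–Mukai transforms. Their periodic cyclic homology is not presented as the cohomology of a variety.

The Calabi–Yau hypothesis enters only at the last step. The rest of the proof gives the following formula. For a matrix $M$, write $M^{(p)}$ for the matrix of $p$-th powers of its entries.

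**Theorem 1.3.** *Let $\mathcal A$ be any family, and let $M_i$ be the matrix of the cap product with $\kappa(\partial_i)$ on $HH_*(\mathcal A)$. For almost all $\mathfrak m$, the reduction of $HH^{per}_*(\mathcal A)$ has a basis in which*
$$\nabla_{\partial_i}^{\,p}=-c_p\,t^{-p}M_i^{(p)}\qquad(i=1,\dots,n).$$
*The constant $c_p$ is nonzero and depends only on $p$.*

For $\mathbb Z$-graded families, formulas of this kind are due to [PVV] and Rezchikov [Re], and only Section 5 is then needed to deduce Theorem 1.2. Their methods do not directly cover the $\mathbb Z/2$-graded case.

These results fall short of Conjecture 1.1 for arbitrary smooth proper families. Without the Calabi–Yau hypothesis, we show only that vanishing $p$-curvature is equivalent to $M_1=\dots=M_n=0$. We do not know whether this forces algebraic solutions.

### 1.2. Methods of proof

#### 1.2.1. Replacing the polarization

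Katz first deduces from the vanishing of the $p$-curvature that the Hodge filtration is horizontal. The monodromy then preserves a lattice and a definite Hermitian form, so it is finite. For categories, the lattice is conjectural [KKP] and no polarization is available.

For a Calabi–Yau category, however, Hochschild cohomology acts faithfully on Hochschild homology. A horizontal Hodge filtration therefore makes the category itself formally constant. Smoothness and properness then turn the formal trivialization into an algebraic one.

#### 1.2.2. Periodic complex cobordism

Chen expresses the $p$-curvature of a *linear* deformation as a $C_p$-equivariant cap product [Ch], building on [Ch2]; see also [Se]. A construction of Pomerleano–Seidel [PS] makes every one-parameter family linear. It remains to compare the equivariant cap product with the ordinary one.

This comparison is a Cartier isomorphism with coefficients in a bimodule, of the type studied by Kaledin [Kal] and Lipshitz–Treumann [LT]. In the $\mathbb Z$-graded case, such isomorphisms come from topological Hochschild homology [Ma1], [Re]. A $2$-periodic algebra needs a periodic base. We spread it out over periodic complex cobordism, where the obstruction to a relative Frobenius vanishes for parity reasons.

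### 1.3. A local monodromy theorem for families

By [Ch, Theorem 1.2], the $t$-connection is regular with rational exponents. Hence
$$HH^{per}_*(\mathcal A)=\mathcal H\otimes_KK((t)),\qquad \mathcal H=\bigoplus_{\alpha\in\mathbb Q\cap[0,1)}\ \bigcup_N\ker(\nabla_{t\partial_t}-\alpha)^N. \tag{1.1}$$
The finite-dimensional $K$-vector space $\mathcal H$ is stable under the $\nabla_{\partial_i}$. It is the categorical counterpart of the vanishing cohomology in a $\mu$-constant family of singularities.

**Theorem 1.4.** *Let $\mathcal A$ be any family over the function field of a curve. Then $(\mathcal H,\nabla)$ has regular singularities and quasi-unipotent local monodromy. If $M_1^r=0$, the Jordan blocks of the local monodromy have size at most $r$.*

### Organization

Section 2 fixes notation. Section 3 constructs the Cartier isomorphism, and Section 4 proves Theorem 1.3. Theorem 1.2 is proved in Section 5. Section 6 contains the applications.

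## 2. The Getzler–Gauss–Manin connection

### 2.1. The connection

We identify d($\mathbb Z/2$)g algebras over a ring $Q$ with dg algebras over $Q[u^{\pm1}]$, where $u$ has homological degree $2$. Chain-level formulas follow [Ch, Section 2] and use models that are free over $Q$.

Let $\partial$ be a derivation of $Q$, extended to $\mathcal A$ by choosing a basis. Differentiating the structure maps $\mu$ of $\mathcal A$ gives the Kodaira–Spencer cocycle $\kappa(\partial)=\partial\mu$. Getzler's connection [Ge] on $(CC_*(\mathcal A)((t)),b+tB)$ is
$$\nabla_\partial=\partial-t^{-1}\iota_{\kappa(\partial)},\qquad \iota_\phi=e_\phi+tE_\phi, \tag{2.1}$$
where $e_\phi$ induces the cap product with $\phi$. On homology the connection is flat. It is compatible with base change, finite products and Morita equivalence [Ge], [Sh].

If $\Omega$ is a Calabi–Yau class, then
$$HH^*(\mathcal A)\to HH_*(\mathcal A),\qquad \phi\mapsto e_\phi(\Omega) \tag{2.2}$$
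is an isomorphism.

### 2.2. Models

We use the following extension of Toën's theorem [To], recalled in the proof of [Ch, Theorem 5.2].

**(D)** *The functor sending an $\mathbb E_\infty$-ring to its category of smooth proper algebras commutes with filtered colimits.*

Consequently a family has a *model* $(R,O,\mathcal A_O)$, consisting of:

- a finitely generated subring $R\subset\mathbb C$;
- an étale $R[s_1,\dots,s_n]$-algebra $O\subset K$, with geometrically integral fibres over $R$ and $\operatorname{Frac}(O\otimes_R\mathbb C)=K$;
- a smooth proper algebra $\mathcal A_O$ over $O$ with $\mathcal A_O\otimes_OK\simeq\mathcal A$.

Any two models agree after enlargement. The *reduction* of $\mathcal A$ at $\mathfrak m$ is its base change to $K_{\mathfrak m}=\operatorname{Frac}(O/\mathfrak mO)$. Since $\partial_i^p=0$ on $K_{\mathfrak m}$, the $p$-curvature along $\partial_i$ is $\nabla_{\partial_i}^p$.

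To *shrink* the model is to invert a nonzero element of $O$. This discards only a proper closed set of ideals $\mathfrak m$. After shrinking, we may assume that $2\in O^\times$, that $O$ is étale over a ring $\mathbb Z[x_1^{\pm1},\dots,x_m^{\pm1}]$, and that $HH_*(\mathcal A_O)$ is finite free. We fix a homogeneous basis $b_1,\dots,b_h$ of it.

## 3. A Cartier isomorphism with coefficients

Let $A$ be an algebra over an $\mathbb E_\infty$-ring $\Lambda$, and let $M$ be a $\Lambda$-linear $A$-bimodule. The group $C_p$ acts on $HH(A/\Lambda,M^{\otimes_Ap})$ by rotation. Put
$$T(A,M)=HH(A/\Lambda,M^{\otimes_Ap})^{tC_p}.$$
This functor is exact in $M$. Indeed, for a cofibre sequence, the mixed terms in the resulting filtration of the $p$-th tensor power are induced from the trivial group.

Now let $\mathcal A$ be a d($\mathbb Z/2$)g algebra over a field $F$ of odd characteristic $p$. The homology of $T(\mathcal A,\mathcal A)$ is the module $HH_*^{C_p,per}(\mathcal A)$ of [Ch], over $F((t))[\theta]$ with $\theta$ odd. An even Hochschild class $\phi$ is an endomorphism of the diagonal bimodule, so it induces an endomorphism $T(\phi)$ of this module.

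Representing $\phi$ on the bar resolution shows that $T(\phi)$ applies the cap product with $\phi$ once in each of the $p$ factors. It is therefore the $C_p$-equivariant cap product of [Ch, Remark 4.18].

**Proposition 3.1.** *Let $\phi_1,\dots,\phi_n\in HH^{even}(\mathcal A_O)$ act on $HH_*(\mathcal A_O)$ by matrices $M_1,\dots,M_n$. After shrinking, the following holds for every homomorphism from $O$ to a field $F$ of characteristic $p$. The module $HH_*^{C_p,per}(\mathcal A_F)$ is free of rank $h$ over $F((t))[\theta]$, with a basis in which $T(\phi_i)$ has matrix $M_i^{(p)}$ for all $i$.*

The proof occupies the rest of this section.

### 3.1. The base ring spectrum

Let $MUP$ be periodic complex cobordism, the Thom spectrum of $ku\to\operatorname{pic}(\mathbb S)$. There is an $\mathbb E_\infty$-map $MUP\to\mathbb Z[u^{\pm1}]$, obtained as follows.

Since $\operatorname{pic}(\mathbb Z)$ is $1$-truncated, the map $ku\to\operatorname{pic}(\mathbb Z)$ factors through $\tau_{\le1}ku=H\mathbb Z$. A map $H\mathbb Z\to\operatorname{pic}(\mathbb Z)$ is determined by its effect on $\pi_0$, because $[H\mathbb Z,\Sigma H\mathbb Z/2]=0$. So the factorization is the standard map $j\mapsto\mathbb Z[2j]$, whose Thom spectrum is $\mathbb Z[u^{\pm1}]$.

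Let $\mathbb S_O$ be the étale $\mathbb S[\mathbb Z^m]$-algebra with $\pi_0\mathbb S_O=O$ [Lu, Theorem 7.5.0.6]. We obtain
$$E=MUP\otimes\mathbb S_O,\qquad \rho:E\to O[u^{\pm1}].$$

Rationally, $\mathbb S_O\otimes\mathbb Q=O_{\mathbb Q}$, and $\mathbb Q[u]$ is a free $\mathbb E_\infty$-algebra. Sending $u$ to the periodicity element of $MUP$ therefore defines an $\mathbb E_\infty$-section of $\rho_{\mathbb Q}$,
$$\sigma:O_{\mathbb Q}[u^{\pm1}]\to E_{\mathbb Q}.$$

Put $T_0=O[u^{\pm1}]^{tC_p}$. Since $O$ is torsion-free, $\pi_*T_0=(O/p)[u^{\pm1}]((t))$ is concentrated in even degrees. Let $\pi:THH(E)\to E$ be the augmentation, and consider
$$\chi:THH(E)\xrightarrow{\ \varphi\ }THH(E)^{tC_p}\xrightarrow{(\rho\pi)^{tC_p}}T_0,$$
where $\varphi$ is the cyclotomic Frobenius.

Write $f:E\to T_0$ for the restriction of $\chi$. It is the Tate-valued Frobenius of $E$ followed by $\rho^{tC_p}$. On a discrete ring the Tate-valued Frobenius is the $p$-th power map [NS, Sections IV.1–IV.2]. By naturality along $\mathbb S_O\to O$,
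$$f(a)=a^p\qquad\text{for }a\in O=\pi_0\mathbb S_O. \tag{3.1}$$

**Lemma 3.2.** *Regard $T_0$ as an $E$-algebra through $f$. Then $\chi$ and $f\pi$ are homotopic as maps of $\mathbb E_1$-algebras over $E$.*

*Proof.* The ring $MUP[\mathbb Z^m]$ is an $\mathbb E_\infty$ Thom spectrum over $G=\mathbb Z\times BU\times\mathbb Z^m$. Its topological Hochschild homology is thus $MUP[\mathbb Z^m]\otimes BG_+$ [RSV]. Étale base change [Ma2] gives $THH(E)\simeq E\otimes BG_+$ as an $E$-algebra.

Maps $THH(E)\to T_0$ of $\mathbb E_1$-algebras over $E$ therefore correspond to pointed maps
$$B^2G=BU\times(\mathbb{CP}^\infty)^m\longrightarrow BGL_1(T_0).$$
The source has only even cells, and $\pi_{2j}BGL_1(T_0)=\pi_{2j-1}T_0=0$ for $j\ge1$. So all such maps are null-homotopic. ∎

### 3.2. The comparison map

For an $\mathbb E_1$-ring $A$ and a bimodule $M$, applying the Tate diagonal levelwise to the cyclic bar construction gives a map
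$$\varphi:THH(A,M)\to THH(A,M^{\otimes_Ap})^{tC_p}.$$
It is natural and lax symmetric monoidal in the pair $(A,M)$. For $M=A$ it is the cyclotomic Frobenius. See [NS, Sections III.2–III.3], and [KMN] for coefficients.

Suppose $(A,M)$ is $E$-linear. Then $\varphi$ is linear over the Frobenius of $THH(E)$. Fix $O\to F$ and put $\Lambda=F[u^{\pm1}]$. Composing with the projection to relative Hochschild homology and extending scalars gives
$$THH(A,M)\otimes_{THH(E),\chi}\Lambda^{tC_p}\longrightarrow T(A_\Lambda,M_\Lambda).$$
We have $THH(A,M)\otimes_{THH(E)}E=HH(A/E,M)$. So by Lemma 3.2 this is a map
$$\Phi_{A,M}:HH(A/E,M)\otimes_{E,f}\Lambda^{tC_p}\longrightarrow T(A_\Lambda,M_\Lambda),$$
natural in $E$-linear pairs.

**Lemma 3.3.** *If $A$ is proper over $E$ and $M$ is a perfect bimodule, then $\Phi_{A,M}$ is an equivalence.*

*Proof.* Both sides are exact in $M$. The map $\Phi_{E,E}$ is an equivalence, being a unit-preserving endomorphism of the free module $\Lambda^{tC_p}$. Hence $\Phi_{E,N}$ is an equivalence for every perfect $E$-module $N$. By properness, this applies to $N=A$.

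Consider the map of pairs $(E,A)\to(A,A\otimes_EA)$ given on bimodules by $a\mapsto a\otimes1$. It induces the standard equivalence $A\simeq HH(A/E,A\otimes_EA)$. On $p$-fold tensor powers it induces the $C_p$-equivariant equivalence
$$A^{\otimes_Ep}\simeq HH\big(A/E,(A\otimes_EA)^{\otimes_Ap}\big).$$
So $\Phi_{A,M}$ is an equivalence for the free bimodule, and hence on the thick subcategory that it generates. ∎

### 3.3. Proof of Proposition 3.1

Extend scalars in $\mathcal A_O\otimes\mathbb Q$ along $\sigma$. This gives a smooth proper algebra over $E_{\mathbb Q}=\operatorname{colim}_NE[1/N]$. By (D), after inverting an integer it descends to a smooth proper $E$-algebra $A$ with $\rho^*A\simeq\mathcal A_O$.

Inverting a further integer, we arrange three more properties.

1. The classes $\sigma(\phi_i)$ descend to bimodule endomorphisms $\tilde\phi_i$ of $A$ with $\rho^*\tilde\phi_i=\phi_i$. This is possible because the diagonal bimodule is compact.
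2. The classes $\sigma(b_j)$ descend to a basis of the $E$-module $HH(A/E)$. Indeed, the cone of the map from the corresponding free module is perfect and rationally zero.
3. In this basis, $\tilde\phi_i$ has matrix $M_i$, with entries viewed in $\pi_0E$ through $O=\pi_0\mathbb S_O$. These are finitely many equalities, and they hold rationally.

None of these choices depends on $p$.

Since $A$ is smooth, Lemma 3.3 applies to $M=A$. The images of the basis vectors under $\Phi_{A,A}$ form a basis of $HH_*^{C_p,per}(\mathcal A_F)$. By naturality in $M$, the matrix of $T(\phi_i)$ in this basis is $f(M_i)$. By (3.1), this is $M_i^{(p)}$. ∎

## 4. The $p$-curvature and the Kodaira–Spencer class

### 4.1. Chen's formula for an arbitrary family

Let $p$ be odd. There is a decomposition $HH_*^{C_p,per}=HH^{per}_*\oplus HH^{per}_*\theta$. Write $\bigcap^{C_p}(\phi)$ for the endomorphism of $HH^{per}_*$ obtained by reducing $T(\phi)$ modulo $\theta$. By [Ch, Remark 4.20], this is the operation so denoted there.

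We use the following result, which is [Ch, Proposition 4.10 and Section 4.2] in the form given in [Ch, Remark 4.12].

**Theorem 4.1** (Chen). *There is a constant $c_p$, determined by the Kontsevich–Soibelman operad, with the following property. Let $\mathcal B$ be a d($\mathbb Z/2$)g algebra that is free over a commutative $\mathbb F_p$-algebra. Let $\phi$ be an even Hochschild cocycle of length one with $\phi\circ\phi=0$. Then $\iota_\phi^p$ is a chain map, and it induces $c_p\bigcap^{C_p}(\phi)$ on $HH^{per}_*(\mathcal B)$.*

The value of $c_p$ is discussed in [Ch, Remark 4.20]. We need only that it is nonzero, which can be checked directly.

Take $\mathcal B=\mathbb F_p[s,\epsilon]$ over $\mathbb F_p[s]$, with $\epsilon$ odd, $\epsilon^2=0$ and $d\epsilon=s$. Let $\phi=\partial/\partial\epsilon$. The classes $1\otimes\epsilon^{\otimes j}$, $j\geq0$, form an $\mathbb F_p$-basis of $HH_*(\mathcal B)$, and they are all even. Hence $HH^-_*$ has no $t$-torsion and $HH^-_*/t=HH_*$. Up to sign, $e_\phi$ lowers $j$ by one, so $e_\phi^p\ne0$. Thus $\iota_\phi^p\ne0$ on $HH^{per}_*$, and $c_p\ne0$.

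**Lemma 4.2.** *Let $\mathbf k$ be a field of odd characteristic $p$, let $F$ be a finite separable extension of $\mathbf k(s)$, and let $\partial=\partial/\partial s$. For every d($\mathbb Z/2$)g algebra $\mathcal A$ over $F$,*
$$(t\nabla_\partial)^p=-c_p\bigcap\nolimits^{C_p}(\kappa(\partial))\quad\text{on }HH^{per}_*(\mathcal A).$$

*Proof.* Following [PS], adjoin a graded-central odd variable $\epsilon$ with $\epsilon^2=0$, and set
$$\mathcal B=\mathcal A[\epsilon]\otimes_{\mathbf k}F,\qquad d\epsilon=1\otimes s-s\otimes1.$$
We regard $\mathcal B$ as an $F$-algebra through the second factor.

The element $d\epsilon$ is a non-zero-divisor in $F\otimes_{\mathbf k}F$, with quotient $F\otimes_{\mathbf k(s)}F$. By separability, this quotient has $F$ as a direct factor. So $\mathcal B$ is quasi-isomorphic to a product $\mathcal A\times\mathcal A'$. Both sides of the formula respect quasi-isomorphisms and products, so it suffices to treat $\mathcal B$.

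Choose a $\mathbf k$-basis of $\mathcal A[\epsilon]$ containing the unit. In this basis the product of $\mathcal B$ is constant and the differential is linear in $s$. The Kodaira–Spencer cocycle is $\phi=\partial/\partial\epsilon$, which has length one and square zero.

The operator $\iota_\phi$ has constant coefficients, so it commutes with $\partial$. Since $\partial^p=0$,
$$(t\nabla_\partial)^p=(t\partial-\iota_\phi)^p=-\iota_\phi^p.$$
Now apply Theorem 4.1. ∎

### 4.2. Proof of Theorem 1.3

Apply Proposition 3.1 with $\phi_i=\kappa(\partial_i)$ and $F=K_{\mathfrak m}$, and reduce the resulting basis modulo $\theta$. This gives a basis of $HH^{per}_*(\mathcal A_F)$ in which $\bigcap^{C_p}(\kappa(\partial_i))$ has matrix $M_i^{(p)}$.

For each $i$, apply Lemma 4.2 with $s=s_i$ and $\mathbf k=(R/\mathfrak m)(s_j:j\ne i)$. This gives the stated formula. ∎

It remains to see that the connection of the reduced algebra is the reduction of the original connection. This follows from the next lemma. Its first assertion is the degeneration statement conjectured in [KS], which serves here to control base change.

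**Lemma 4.3.** *After shrinking, $HH^-_*(\mathcal A_O)$ is free of rank $h$ over $O[[t]]$. The formation of $HH^{per}_*$ commutes with $O((t))\to O'((t))$ for every $O$-algebra $O'$.*

*Proof.* Put $P=HH_*(\mathcal A_O)$. The ring $O$ has finite global dimension, so $CC_*(\mathcal A_O)$ is homotopy equivalent to $P$ [Ch, Section 5, Claim 1]. Homotopy transfer gives a differential $\delta\in t\operatorname{End}(P)[[t]]$ that computes negative cyclic homology after any base change.

Let $F$ be the residue field of a maximal ideal of $O$. By Proposition 3.1, $HH^{per}_*(\mathcal A_F)$ has dimension $h$, so $\delta$ vanishes over $F$. The ring $O$ is reduced and Jacobson, so $\delta=0$. ∎

## 5. Proof of Theorem 1.2

**Proposition 5.1.** *A family whose Kodaira–Spencer classes vanish is isotrivial.*

*Proof.* Spread $\mathcal A$ out over an étale $\mathbb C[s_1,\dots,s_n]$-algebra $Q$ with fraction field $K$. Hochschild cohomology of a smooth algebra commutes with localization. So after localizing $Q$, we may assume that $H^*(\mathcal A_Q)$ is free and that the $\kappa(\partial_i)$ vanish over $Q$.

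Choose a closed point with fibre $\mathcal A_0$. Translate the coordinates so that the completion of $Q$ there is $\hat Q=\mathbb C[[s_1,\dots,s_n]]$, with maximal ideal $\mathfrak n$.

*Step 1: a formal trivialization.* By homotopy transfer, $\mathcal A_{\hat Q}$ is equivalent to an $A_\infty$-algebra $(V\otimes\hat Q,\mu)$ with $V$ finite-dimensional. Let
$$\mathfrak g=\prod_{k\ge0}\operatorname{Hom}(V[1]^{\otimes k},V[1])$$
with the Gerstenhaber bracket, and let $D=\sum s_i\partial_i$. Each $\partial_i\mu$ is a coboundary, so
$$D\mu=[\mu,\xi]\quad\text{for some even }\xi\in\mathfrak n\,\mathfrak g[[s]]. \tag{5.1}$$

Property (5.1) is preserved under conjugation by any $g\in\exp(\mathfrak n\,\mathfrak g^{even}[[s]])$. The element $\xi$ is replaced by $g\xi g^{-1}-(Dg)g^{-1}$.

Let subscripts denote homogeneous components in $s$. Suppose that $\mu=\mu_0+\mu_r+\mu_{r+1}+\cdots$ with $r\ge1$. The degree $r$ part of (5.1) reads
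$$r\mu_r=[\mu_0,\xi_r].$$
Conjugation by $\exp(\xi_r/r)$ therefore removes $\mu_r$. Iterating and passing to the limit, we find that $\mu$ is conjugate to the constant structure $\mu_0$.

*Step 2: a Morita equivalence over $\hat Q$.* The conjugating element is an $A_\infty$-morphism $g:(V\otimes\hat Q,\mu_0)\to(V\otimes\hat Q,\mu)$, congruent to the identity modulo $\mathfrak n$. It may have a component of length zero, which lies in $\mathfrak n(V\otimes\hat Q)$.

Pull back the left action on the diagonal bimodule along $g$. The sums involved converge $\mathfrak n$-adically. We obtain an $A_\infty$-bimodule $N$ with underlying module $V\otimes\hat Q$, which reduces to the diagonal modulo $\mathfrak n$.

The units act on $N$ by maps that are quasi-isomorphisms modulo $\mathfrak n$, hence quasi-isomorphisms by Nakayama's lemma. These maps are idempotent on cohomology, so $N$ is cohomologically unital. It therefore defines an object of the derived category of $\mathcal A_0\otimes\mathcal A_{\hat Q}^{op}$.

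The cohomology of $N$ is finitely generated over the regular local ring $\hat Q$, so $N$ is perfect over $\hat Q[u^{\pm1}]$. A module over a smooth algebra that is perfect over the base is perfect [TV, Lemma 2.8]. Thus $N$ is perfect as a bimodule, and also on each side.

Consider the maps
$$\mathcal A_0\otimes\hat Q\to\operatorname{End}_{\mathcal A_{\hat Q}}(N),\qquad \operatorname{Hom}_{\mathcal A_{\hat Q}}(N,\mathcal A_{\hat Q})\otimes_{\mathcal A_0\otimes\hat Q}N\to\mathcal A_{\hat Q}. \tag{5.2}$$
Their cones are perfect over $\hat Q[u^{\pm1}]$ and vanish modulo $\mathfrak n$. By Nakayama's lemma they vanish. So $N$ is a Morita equivalence.

*Step 3: algebraization.* The ring $\hat Q$ is the filtered union of its finitely generated $Q$-subalgebras. The perfect bimodule $N$ descends to one of them, say $Q'$. After enlarging $Q'$, the perfect cones of (5.2) vanish over $Q'$.

The map $Q\to Q'$ is injective, so $Q'\otimes_QK$ is a nonzero finitely generated $K$-algebra. Let $L$ be its residue field at a maximal ideal. Then $L/K$ is finite, and $N_L$ is a Morita equivalence between $\mathcal A_0\otimes L$ and $\mathcal A\otimes_KL$. ∎

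*Proof of Theorem 1.2.* The implication (b)⇒(a) is clear.

(a)⇒(c). By Theorem 1.3, the entries of each $M_i$ vanish in $K_{\mathfrak m}$ for a dense set of $\mathfrak m$. A nonzero element of $O$ is nonzero in $K_{\mathfrak m}$ for almost all $\mathfrak m$. Hence $M_i=0$. In particular $e_{\kappa(\partial_i)}(\Omega)=0$, and (2.2) gives $\kappa(\partial_i)=0$.

(c)⇒(d) is Proposition 5.1.

(d)⇒(b). By Morita invariance, over $L$ the connection is that of the constant family $\mathcal A_0\otimes L$. A basis of $HH^-_*(\mathcal A_0)$ therefore gives a horizontal basis of $HH^-_*(\mathcal A\otimes_KL)$. This already proves the last assertion of the theorem.

It also shows that $\nabla_{\partial_i}$ preserves $HH^-_*$. By (2.1) and Lemma 4.3, $t\nabla_{\partial_i}$ induces $-M_i$ on $HH^-_*/t=HH_*$. So $M_i=0$, and Theorem 1.3 gives (b). ∎

**Remark 5.2.** If $\mathcal A$ is $\mathbb Z$-graded, then $\xi$ in (5.1) can be taken of degree zero, and the Morita equivalence is $\mathbb Z$-graded.

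## 6. Further applications

### 6.1. The local monodromy theorem

We first justify (1.1). Put $K_0=\operatorname{Frac}O$ and embed it in $\mathbb C$. By [Ch, Theorem 1.2] and Lemma 4.3, the $t$-connection over $K_0((t))$ is regular with rational exponents. The formal classification of regular connections then gives (1.1), already over $K_0$.

The $t$-connection is defined in [Ch, Section 2.4] from two operators: the Getzler–Gauss–Manin connection for rescaling the differential, and a grading operator. The first commutes with $\nabla_{\partial_i}$ by flatness. The second does so because (2.1) is homogeneous of degree zero. Hence $\mathcal H$ is stable under the $\nabla_{\partial_i}$.

*Proof of Theorem 1.4.* Write $\partial=\partial_1$. The cocycle $\kappa(\partial)$ has no component of length zero. By smoothness, its class is nilpotent [Ch, proof of Corollary 4.2]. So $M_1^r=0$ for some $r$.

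Let $e$ be a basis of $HH^{per}_*(\mathcal A_O)$. Choose $g\in GL_h(K_0((t)))$ such that $eg$ is a basis of $\mathcal H$. Let $C\in\operatorname{Mat}_h(K_0)$ be the matrix of $\nabla_\partial$ in that basis.

The coefficients of $g$ may involve infinitely many denominators, so we truncate it. Choose a matrix $g'$ of Laurent polynomials such that
$$\gamma=g^{-1}g'\in1+t\operatorname{Mat}_h(K_0[[t]]).$$
After shrinking, $g'\in GL_h(O((t)))$.

In the basis $eg'$, the matrix of $\nabla_\partial$ has entries in $O((t))$. It also equals $\gamma^{-1}C\gamma+\gamma^{-1}\partial\gamma$. So its entries lie in $O[[t]]$, and its constant term is $C$.

Modulo $\mathfrak m$, the $p$-curvature of $\partial+C$ is therefore the constant term of the matrix of $\nabla_\partial^p$. By Theorem 1.3, its $r$-th power vanishes for almost all $\mathfrak m$.

Katz's criterion says that a connection on a curve with this property is regular and has quasi-unipotent local monodromy, with Jordan blocks of size at most $r$ [Ka1, Theorem 13.0]; see also [Ch, Theorem 5.3]. Applying it to $\partial+C$ proves the theorem. ∎

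### 6.2. Rigidity of Calabi–Yau families

For varieties, finite monodromy makes the period map constant, by an argument that uses the polarization. Theorem 1.2 gives an arithmetic substitute.

**Corollary 6.1.** *Let $\mathcal A$ be a smooth proper family of $\mathbb Z$-graded dg categories over a smooth connected complex variety $S$, with Calabi–Yau generic fibre. If the monodromy of $HH^{per}_0\oplus HH^{per}_1$ is finite, then the generic fibre is isotrivial. This holds in particular if $\pi_1(S(\mathbb C))$ is finite.*

*Proof.* The connections on $HH^{per}_0$ and $HH^{per}_1$ are regular [PVV]. Since their monodromy is finite, they become trivial on a finite étale cover of $S$. The trivialization spreads out, so the $p$-curvature vanishes for almost all $\mathfrak m$. Now apply Theorem 1.2 and Remark 5.2. ∎

By Theorem 1.3, what remains of Conjecture 1.1 for smooth proper categories is the following question.

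**Question 6.2.** Suppose the Kodaira–Spencer classes of a family act by zero on Hochschild homology. Must $\nabla$ have a full set of algebraic solutions?

## References

- [Ch] Z. Chen, *$p$-curvature in non-commutative Hodge theory and the Kontsevich-Soibelman operad*, arXiv:2609.26765.
- [Ch2] Z. Chen, *The Getzler-Gauss-Manin connection and Kontsevich-Soibelman operations on the periodic cyclic homology*, arXiv:2601.16437.
- [EG] H. Esnault, M. Groechenig, *The Grothendieck-Katz conjecture for privileged local systems*, arXiv:2606.16873.
- [Ge] E. Getzler, *Cartan homotopy formulas and the Gauss-Manin connection in cyclic homology*, Israel Math. Conf. Proc. 7 (1993).
- [Kal] D. Kaledin, *Spectral sequences for cyclic homology*, Progr. Math. 324 (2017).
- [Ka1] N. Katz, *Nilpotent connections and the monodromy theorem: applications of a result of Turrittin*, Publ. Math. IHÉS 39 (1970).
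- [Ka2] N. Katz, *Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration)*, Invent. Math. 18 (1972).
- [KKP] L. Katzarkov, M. Kontsevich, T. Pantev, *Hodge theoretic aspects of mirror symmetry*, Proc. Sympos. Pure Math. 78 (2008).
- [KMN] A. Krause, J. McCandless, T. Nikolaus, *Polygonic spectra and TR with coefficients*, arXiv:2302.07686.
- [KS] M. Kontsevich, Y. Soibelman, *Notes on $A_\infty$-algebras, $A_\infty$-categories and non-commutative geometry*, Lecture Notes in Phys. 757 (2009).
- [LL] Y. H. J. Lam, D. Litt, *$p$-Curvature and non-abelian cohomology*, arXiv:2601.07933.
- [LT] R. Lipshitz, D. Treumann, *Noncommutative Hodge-to-de Rham spectral sequence and the Heegaard Floer homology of double branched covers*, J. Eur. Math. Soc. 18 (2016).
- [Lu] J. Lurie, *Higher Algebra* (2017).
- [Ma1] A. Mathew, *Kaledin's degeneration theorem and topological Hochschild homology*, Geom. Topol. 24 (2020).
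- [Ma2] A. Mathew, *THH and base-change for Galois extensions of ring spectra*, Algebr. Geom. Topol. 17 (2017).
- [NS] T. Nikolaus, P. Scholze, *On topological cyclic homology*, Acta Math. 221 (2018).
- [PS] D. Pomerleano, P. Seidel, *The quantum connection, Fourier-Laplace transform, and families of $A_\infty$-categories*, arXiv:2308.13567.
- [PVV] A. Petrov, D. Vaintrob, V. Vologodsky, *The Gauss-Manin connection on the periodic cyclic homology*, Selecta Math. 24 (2018).
- [Re] S. Rezchikov, *Noncommutative Cartier formulae*, arXiv:2607.05360.
- [RSV] N. Rasekh, B. Stonek, G. Valenzuela, *Thom spectra, higher THH and tensors in $\infty$-categories*, Algebr. Geom. Topol. 22 (2022).
- [Se] P. Seidel, *P-curvature from a TQFT viewpoint*, arXiv:2611.07943.
- [Sh] N. Sheridan, *Formulae in noncommutative Hodge theory*, J. Homotopy Relat. Struct. 15 (2020).
- [To] B. Toën, *Anneaux de définition des dg-algèbres propres et lisses*, Bull. Lond. Math. Soc. 40 (2008).
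- [TV] B. Toën, M. Vaquié, *Moduli of objects in dg-categories*, Ann. Sci. École Norm. Sup. 40 (2007).
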